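# Hall's theorem in higher dimensions: the threshold for extending and completing Latin hypercuboids

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $d\ge3$, we show that the thinnest nonextendible and the thinnest noncompletable $d$-dimensional Latin hypercuboids of order $n$ both have $(2^{1-d}+o(1))n$ layers. In particular, for large $n$ every $n\times n\times k$ Latin cuboid with $k\le(1/4-\varepsilon)n$ can be completed to a Latin cube, and $1/4$ is best possible. We also show that the optimal constant in Häggkvist's 1989 problem on avoiding $(m,m,m)$-arrays is asymptotically $1/4$.

## 1. Introduction

A subset of $[n]^d$ is *$m$-regular* if it has exactly $m$ points on every axis-parallel line. A *layer* is a 1-regular set. Layers are permutations when $d=2$ and Latin squares when $d=3$. A $d$-dimensional $n\times\dots\times n\times k$ *Latin hypercuboid* is a sequence of $k$ disjoint layers. It is *extendible* if one more layer can be added, and *completable* if it can be extended to $n$ layers.

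M. Hall [13] proved that every Latin rectangle is completable. Horák [15] showed in 1982 that this fails for $d=3$. Let $\mathrm{NE}_d(n)$ and $\mathrm{NC}_d(n)$ be the least $k$ for which there is a nonextendible, respectively noncompletable, hypercuboid. Clearly $\mathrm{NC}_d(n)\le \mathrm{NE}_d(n)$. The latter is the number of layers that the greedy algorithm is guaranteed to build.

### Previous results

The survey of Bowtell, Devillers, Kündgen, Ó Catháin and Wanless [3] records the following bounds for $d\ge 3$ and large $n$.

* Work of Kochol and of Bryant, Cavenagh, Maenhaut, Pula and Wanless [4] gives $\mathrm{NC}_d(n)\le\lceil n/2\rceil$. It also gives $\mathrm{NE}_d(n)\le (n-1)/2$ when $n\equiv3\pmod 4$, and $\mathrm{NE}_d(n)\le 3n/4+O(1)$ otherwise.
* For a small constant $\gamma>0$, we have $\mathrm{NE}_3(n)\ge\gamma n$, by Andrén's thesis and Andrén, Casselgren and Öhman [1]. Casselgren and Pham [6] proved $\mathrm{NE}_4(n)\ge\gamma n$ for even $n$.
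* The only lower bound recorded for completion is $\mathrm{NC}_d(n)\ge2$.

The survey asks whether $\mathrm{NE}_d(n)/n$ has a positive limit, whether $\mathrm{NE}_3(n)\le n/2$ for all large $n$, whether $\mathrm{NC}_d(n)\to\infty$, and whether $\mathrm{NE}_d(n)/\mathrm{NC}_d(n)$ is bounded. In October 2026, Cambie and Wanless [5] still listed as open whether a Latin cube can get stuck earlier than halfway. Keevash's general theorem [16] should yield an unspecified linear lower bound, but it requires much stronger extension properties than are available near the threshold.

A closely related problem concerns *$(m,m,m)$-arrays*, which are subsets of $[n]^3$ with at most $m$ points on each line. Such a set is *avoidable* if some Latin square is disjoint from it. Häggkvist [12] conjectured that $m\le\gamma n$ forces avoidability for some $\gamma>0$. This was proved with a small $\gamma$ (see [1, 3]). The best upper bound on $\gamma$ was $1/3$, due to Pebody (see [7]).

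### New results

**Theorem 1.** For every fixed $d\ge3$,
$$\mathrm{NC}_d(n)=(2^{1-d}+o(1))n\qquad\text{and}\qquad \mathrm{NE}_d(n)=(2^{1-d}+o(1))n .$$
Moreover, for $\varepsilon>0$ and large $n$, every $m$-regular subset of $[n]^d$ with $m\ge(1-2^{1-d}+\varepsilon)n$ is a disjoint union of layers.

This answers all the questions above affirmatively.

**Theorem 2.** For $\varepsilon>0$ and large $n$, every $(m,m,m)$-array with $m\le(1/4-\varepsilon)n$ is avoidable. For every $n$ there is an unavoidable one with $m=\lceil n/4\rceil+1$.

### Method and credit

We follow the strategy that Schmand, Schröder and Vargas Koch [19] used for greedy tournament scheduling. Whatever rounds have been played, what remains is regular of known degree, so a degree theorem supplies the continuation. For sharpness, one decomposes an obstruction into legal rounds. In their setting the Hajnal–Szemerédi theorem and resolvable designs do these two jobs. Here both are done by a new decomposition theorem, Theorem 3.

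Its proof follows the absorption scheme of Delcourt and Postle [9] and Keevash [17]. We use Keevash's splitting and elimination operations, and regularity boosting in the spirit of [11]. The partite integral absorber (Lemmas 6 and 9) is constructed here.

For $d=3$, our parity obstruction is a tripartite form of Lee's construction for Steiner triple systems [18]. The analogue of Theorem 2 for those systems was recently proved by Delcourt, Lesgourgues and Postle [8], using discharging and Lee's reduction. For Latin squares we use a fixed-point argument instead.

## 2. The decomposition theorem

Throughout, $n$ is large. Implicit constants may depend on the dimension and on fixed parameters such as $\eta,\gamma,\delta,\varepsilon$. They never depend on $n$ or on the parameter $\theta$, which always satisfies $n^{-1/2}\le\theta=o(1)$. Sets and multisets are identified with their multiplicity functions.

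**Grids.** A *grid* is a product $\Omega=V_1\times\dots\times V_r$ with $r\ge2$ and $\eta n\le|V_i|\le n$. A *flat* is obtained by fixing some coordinates, and the others are its *directions*. *Lines* and *planes* are flats with one and two directions. A *matching* is a set of points, no two on a line. A multiset of points or lines is *$\theta$-sparse* if each plane contains at most $\theta n$ of its members. The lines through a $\theta$-sparse multiset of points form a $2\theta$-sparse multiset.

For $f:\Omega\to\mathbb R$ and a line $\ell$, put $\partial f(\ell)=\sum_{x\in\ell}f(x)$. A function on lines is *balanced* if, in each plane, its sums over the two parallel classes of lines agree. Every $\partial f$ is balanced.

**Boxes.** A *box* $B\subseteq\Omega$ is a product of $r$ two-element sets. Its points are *corners*, and its *lines* are the lines through its corners. Collinear corners are *adjacent*. Let $\chi_B$ give the corners alternating signs $\pm1$, so that $\partial\chi_B=0$.

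A *root* is a point $x$, or a pair $x,x'$ of distinct collinear points. A box *on* a root is one containing it. Such a box is specified by $r$, respectively $r-1$, *free coordinates*. Its other corners are *outer*, and its lines missing the root are *fresh*.

Subtracting $\pm\chi_B$ replaces $\delta_x$, respectively $\delta_x-\delta_{x'}$, by a signed sum of the outer corners without changing any line sum. We call this an *exchange*. It has three properties.

* An outer corner adjacent to a root point has that point's sign, and its other $r-1$ lines are fresh.
* All lines through the remaining outer corners are fresh.
* Each fresh line contains two outer corners, of opposite signs.

**Rich pairs.** Let $\mathcal L$ be a set of lines, and call the other lines *dead*. Let $\mathcal A$ be a set of points lying on no dead line. The pair $(\mathcal L,\mathcal A)$ is *rich* if, for a fixed $\eta>0$, the following hold.

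* **(R1)** On every point $x\in\Omega$ there are at least $\eta n^r$ boxes in which each outer corner lies in $\mathcal A$ or on a dead line through $x$.
* **(R2)** On every two-point root contained in $\mathcal A$ or in a dead line, there are at least $\eta n^{r-1}$ boxes with all outer corners in $\mathcal A$.

We call these boxes *good*. A set $H\subseteq[n]^d$ is *rich* if the pair (all lines, $H$) is rich.

**Theorem 3.** Let $(\mathcal L,\mathcal A)$ be rich. Suppose some $w:\mathcal A\to[\eta/n,1/(\eta n)]$ satisfies $\partial w=\mathcal L$. Then, for large $n$, some $M\subseteq\mathcal A$ satisfies $\partial M=\mathcal L$.

**Corollary 4.** For large $n$, every rich $m$-regular set $H\subseteq[n]^d$ is a disjoint union of layers.

*Proof.* Richness gives $m\ge\eta n$. In the grid $[n]^d\times[m]$, take $\mathcal A=H\times[m]$ and $w=1/m$. Let the dead lines be $\{t\}\times[m]$ for $t\notin H$.

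Products of good boxes for $H$ with pairs from $[m]$ verify (R1) and (R2). For a root $(t,c),(t,c')$, use the good boxes on the single point $t$. Theorem 3 gives a set $M$, whose $m$ slices are layers partitioning $H$. ∎

**The lower bounds in Theorem 1.** Suppose each line has at most $(2^{1-d}-\varepsilon)n$ points outside $H$. Choose the free coordinates of a box one at a time. Each choice creates at most $2^{d-1}$ outer corners, each on a line already determined. So at least $\varepsilon n$ choices keep all these corners in $H$. Thus
$$\text{if every line has at most }(2^{1-d}-\varepsilon)n\text{ points outside }H,\text{ then }H\text{ is rich.}\tag{1}$$
Corollary 4 now gives the last assertion of Theorem 1. The complement of $k$ disjoint layers is $(n-k)$-regular, so $\mathrm{NC}_d(n)\ge(2^{1-d}-o(1))n$.

We prove Theorem 3 in Sections 3–5, the upper bounds in Section 6, and the positive part of Theorem 2 in Section 7.

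### Standard tools

**Concentration.** We use Chernoff's bounds, including the following sequential form. If variables in $[0,K]$ are revealed in turn and their conditional means always sum to at most $\Lambda$, then their sum exceeds $2\Lambda$ with probability at most $e^{-\Lambda/(3K)}$.

**Rounding** (Beck and Fiala [2]). If $\|z_j\|_1\le t$ for all $j$, then any reals $\lambda_j$ can be rounded to integers $\lambda_j'$ with $\|\sum_j(\lambda_j-\lambda'_j)z_j\|_\infty\le t$.

To see this, call a coordinate large if the vectors with nonintegral coefficients have total absolute value more than $t$ there. There are fewer large coordinates than such vectors. So we can move these coefficients, preserving the large coordinates, until another becomes integral, and repeat.

**Expanders** (see [14]). Every finite set $N$ carries a multigraph, with degrees bounded by an absolute constant, in which at least $2\min(|S|,|N\setminus S|)$ edges leave each $S\subseteq N$. Hence, by the max-flow min-cut theorem, every $g:N\to\{0,\pm1,\pm2\}$ with sum zero can be written as $\sum c_{xx'}(\delta_x-\delta_{x'})$. Here the sum is over the edges, and $c_{xx'}\in\{0,\pm1\}$.

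**Nibble** (a special case of Ehard, Glock and Joos [10, Theorem 1.2]). Let $\alpha=1/(100r^2)$ and let $\Delta$ be large. Take an $r$-uniform hypergraph with degrees at most $\Delta$, codegrees at most 1 and $\Delta^{O(1)}$ edges. Given $\Delta^{O(1)}$ edge sets $E$, each of size at least $\Delta^{3/2}$, some matching contains at least $(1-\Delta^{-\alpha})|E|/\Delta$ edges of each $E$.

## 3. Integer solutions and random boxes

**Lemma 5.** Every balanced $J$ equals $\partial f$ for some real $f$ with $\|f\|_\infty=O(\|J\|_\infty/n)$. If $J$ is integral, it also equals $\partial f$ for some integral $f$. The functions $\chi_B$ span $\ker\partial$.

*Proof.* For a flat $\Phi$, let $J(\Phi)$ be the sum of $J$ over a parallel class of lines in $\Phi$. Balance makes this independent of the class. Let $\Phi_I(x)$ be the flat through $x$ with directions $I$. Given functions $\nu_i$ on $V_i$, each with sum 1, put
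$$f(x)=\sum_{\emptyset\ne I\subseteq[r]}(-1)^{|I|+1}J(\Phi_I(x))\prod_{i\in I}\nu_i(x_i).\tag{2}$$
When we sum along a line $\ell$ in direction $j$, the terms $I$ and $I\cup\{j\}$ cancel for each nonempty $I\not\ni j$. This leaves $J(\ell)$. Uniform $\nu_i$ give the first claim, and point masses give the second.

Now let $\partial g=0$ and fix a point $o$. By subtracting multiples of $\chi_B$ for boxes on $o$, make $g$ vanish at all points differing from $o$ in every coordinate. The zero line sums then force $g=0$, by induction on the number of coordinates agreeing with $o$. ∎

Maps on the coordinate sets push forward functions on points and on lines, by summing over fibres. Pushing forward commutes with $\partial$, so it preserves balance.

**Lemma 6.** Fix $\delta>0$. Every grid contains a set $S$, with $O(n^\delta)$ points on each line, such that every balanced integral $J$ equals $\partial f$ for some integral $f$ supported on $S$ with $\|f\|_\infty=O(\|J\|_\infty)$.

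*Proof.* Fix an integer $k\ge r/\delta$. Put $b=\lceil n^{1/k}\rceil$ and $N=b^k$. It suffices to treat $\mathbb Z_N^r$. Indeed, we may embed each $V_i$ in $\mathbb Z_N$, extend $J$ by zero, and push the solution forward along retractions $\mathbb Z_N\to V_i$ with bounded fibres.

Let $\sigma(x)\in\{0,\dots,N-1\}$ be the residue of $\sum_i x_i$. Let $S$ consist of the points $x$ for which $\sigma(x)$ has fewer than $r$ nonzero digits in base $b$. Each line has $O(b^{r-1})$ such points.

Define a linear map $R$ recursively. For $x\in S$, put $R\delta_x=\delta_x$. Otherwise let $t_1,\dots,t_r$ be the $r$ lowest nonzero terms in the base-$b$ expansion of $\sigma(x)$, and put
$$R\delta_x=\sum_{\emptyset\neq I\subseteq[r]}(-1)^{|I|+1}R\delta_{x-\sum_{i\in I}t_ie_i}.$$
This step is an exchange, and every point on the right has fewer nonzero digits in its value of $\sigma$.

Thus $\partial R=\partial$. Also, $R\delta_x$ is a signed sum of at most $2^{rk}$ points $x-v\in S$, where the list of shifts $v$ depends only on $\sigma(x)$. A given point therefore receives at most $2^{rk}$ contributions for each value of $\sigma$. Hence
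$$\|Rg\|_1=O(\|g\|_1),\qquad \|Rg\|_\infty=O(N\|g\|_\infty).$$

Let $f_1$ and $f_0$ be the real and integral solutions from Lemma 5. Write $f_1-f_0=\sum\lambda_B\chi_B$. Then $Rf_1=Rf_0+\sum\lambda_BR\chi_B$ has entries $O(\|J\|_\infty)$. Since $\|R\chi_B\|_1=O(1)$, we can round the $\lambda_B$ to integers while changing each entry by $O(1)$. The result is integral, is supported on $S$, and has line sums $J$. ∎

Each fresh line of a box has one of the free coordinates among its fixed coordinates. As that coordinate varies, the line runs through distinct lines of one plane. Consequently:

$(\ast)$ If $Z$ is a $\theta$-sparse set of lines, then only an $O(\theta)$ proportion of the boxes on any root have a fresh line in $Z$.

**Lemma 7.** Take a list of roots whose points form a $\theta$-sparse multiset, and a $\theta$-sparse set $Z$ of lines. For each root, permit at least a fixed positive proportion of the boxes on it. There is a random choice of one permitted box per root such that:

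1. the fresh lines are all distinct and lie outside $Z$;
2. the corners form an $O(\theta)$-sparse multiset;
3. any given line is fresh in some chosen box with probability $O(\theta)$.

*Proof.* Process the roots in order. Choose uniformly among the permitted boxes whose fresh lines avoid $Z$ and all earlier fresh lines. Stop if the chosen corners cease to be $C\theta$-sparse, where $C$ is a large constant. By $(\ast)$, at least half of the permitted boxes are available at every step.

Consider the corner obtained from a root point $x$ by changing the coordinates in a set $I$ to their free values. Let $\Phi$ be a flat with directions $I'$. The corner can lie in $\Phi$ only if $x$ lies in the flat containing $\Phi$ with directions $I\cup I'$. In that case it does so with conditional probability $O(n^{-|I\setminus I'|})$.

If $|I\cup I'|\ge2$, the larger flat contains at most $\theta n^{|I\cup I'|-1}$ root points. So these conditional probabilities sum to $O(\theta n^{|I'|-1})$, with a constant independent of $C$.

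For planes this sum is $O(\theta n)$. By concentration, the process finishes with probability $1-o(1)$ if $C$ is large. A fresh line in direction $i$ contains a corner with $I\not\subseteq\{i\}$, so the same estimate gives item 3. Finally, condition on success. ∎

## 4. The absorber

A multiset $\mathcal F$ of points *spans* a multiset $X$ of lines if every balanced integral $J$ with $|J|\le X$ equals $\partial f$ for some integral $f$ with $|f|\le\mathcal F$. Equivalently, each copy of a point in $\mathcal F$ may be used with coefficient $0$ or $\pm1$.

**Lemma 8.** Let $(\mathcal L,\mathcal A)$ be rich. Suppose $X$ is supported on $\mathcal L$ and is spanned by a $\theta$-sparse multiset $\mathcal F$. Then there is a random $O(\theta)$-sparse multiset $\mathcal F'$ of points of $\mathcal A$ that spans $X$ and satisfies, for every line $\ell$,
$$\partial\mathcal F'(\ell)\le X(\ell)+O(1),\qquad \Pr[\partial\mathcal F'(\ell)>X(\ell)]=O(\theta).$$

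*Proof.* Call the lines through $\mathcal F$ *old*. By Lemma 7, choose a good box on each member of $\mathcal F$, with fresh lines avoiding the old lines.

For an old line $\ell$, let $N_\ell$ be the set of outer corners on $\ell$. These corners are distinct, because their other lines are fresh, and the sets $N_\ell$ are disjoint. Every outer corner lies in $\mathcal A$, except for those in a set $N_\ell$ with $\ell$ dead.

Fix $K_\ell\subseteq N_\ell$ of size $\min(X(\ell),|N_\ell|)$, and put an expander on $N_\ell$. By (R2) and Lemma 7, choose a good box on each expander edge, with fresh lines avoiding all lines used so far. Let $\mathcal F'$ consist of:

* the sets $K_\ell$;
* the first-round outer corners lying on no old line;
* all second-round outer corners.

These points lie in $\mathcal A$, since $K_\ell$ is empty for dead $\ell$. An old line $\ell$ meets $\mathcal F'$ only in $K_\ell$. Any other line meeting $\mathcal F'$ is fresh in one of the two rounds and contains $O(1)$ of its points. This gives both displayed bounds.

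Given a balanced integral $J$ with $|J|\le X$, represent it using $\mathcal F$ and perform the first-round exchanges. The resulting coefficients on $N_\ell$ lie in $\{0,\pm1\}$ and sum to $J(\ell)$, so $|J(\ell)|\le|K_\ell|$.

Write these coefficients as $h+g$, where $h:K_\ell\to\{0,\pm1\}$ has sum $J(\ell)$. Then $g$ has sum zero and $|g|\le2$, so $g$ is a signed sum of differences along distinct expander edges. Exchanging these differences represents $J$ using $\mathcal F'$. ∎

**Lemma 9.** For $r\ge2$ and $\gamma>0$ there is $\gamma'\in(0,1/2)$ such that every $n^{-\gamma}$-sparse multiset $X$ of lines is spanned by an $n^{-\gamma'}$-sparse multiset.

*Proof.* For $r=2$, formula (2) with point masses gives a spanning multiset of size at most $2|X|$.

Let $r\ge3$. By induction, take an exponent $\beta\le\gamma/2$ that works for $r-1$ and $\gamma/2$. Put $\delta=\beta/(2r)$ and $N=\lceil n^{1-\delta}\rceil$. Choose sets $V_i'\subseteq V_i$ of size $N$, and maps $\pi_i:V_i\to V_i'$ with fibres of size $O(n^\delta)$. Let $\pi_i$ act on the $i$th coordinate of $\Omega$.

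*Step 1: contracting one coordinate.* Let $Y$ be an $n^{-\gamma/2}$-sparse multiset of lines. We construct an $O(n^{\delta-\beta})$-sparse multiset that represents $J-\pi_1J$ for every balanced integral $J$ with $|J|\le Y$.

Let $Y_v$ and $J_v$ be the restrictions to lines in the slice $x_1=v$. Apply induction and then Lemma 8, allowing all lines and points. This gives independent random $O(n^{-\beta})$-sparse multisets $\mathcal F_v$ in $V_2\times\dots\times V_r$ spanning the $Y_v$.

If $\partial f_v=J_v$ for all $v$, then
$$\partial\sum_v(\delta_v-\delta_{\pi_1v})\otimes f_v=J-\pi_1J.$$
Indeed, both sides vanish on lines in direction 1, and they agree slice by slice on the other lines. We therefore use the multiset $\sum_v(\delta_v+\delta_{\pi_1v})\otimes\mathcal F_v$.

A plane inside a slice contains $O(n^{1+\delta-\beta})$ of its points. A plane $V_1\times\ell$ contains $2\sum_v\partial\mathcal F_v(\ell)$ of them. We have $\sum_vY_v(\ell)\le n^{1-\gamma/2}$. The excesses $(\partial\mathcal F_v(\ell)-Y_v(\ell))_+$ are independent, bounded, and have mean $O(n^{-\beta})$. Concentration gives the required sparsity.

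*Step 2: contracting all coordinates.* Each of $X,\ \pi_1X,\ \dots,\ X'=\pi_r\cdots\pi_1X$ is $n^{-\gamma/2}$-sparse. Apply Step 1 in each coordinate in turn. It remains to span $X'$, which we regard as a multiset of lines of $\Omega'=\prod_i V'_i$. Each plane contains at most $n^{1-\gamma/2}\le N$ of its members.

*Step 3: the small grid.* On each copy of a line in $X'$, choose an independent uniform point of $\Omega'$. Call the resulting multiset $\mathcal G$. On a given line $\ell$, the expected number of points chosen for lines other than $\ell$ is at most $r-1$. So we may assume this number is $O(\log n)$ for every $\ell$. In particular, each plane contains $O(N\log n)$ points of $\mathcal G$.

Let $J$ be balanced and integral with $|J|\le X'$. For each $\ell$, take $|J(\ell)|$ of the points chosen for $\ell$, with the sign of $J(\ell)$. This gives $g$ with $|g|\le\mathcal G$ and $\|J-\partial g\|_\infty=O(\log n)$.

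Apply Lemma 6 in $\Omega'$ with exponent $\delta/2$. Then $\mathcal G$ together with $O(\log n)$ copies of $S$ spans $X'$. This multiset has $O(N^{1+\delta/2}\log n)\le n^{1-\delta/3}$ points in each plane. Thus $\gamma'=\delta/4$ works. ∎

**Lemma 10.** Let $(\mathcal L,\mathcal A)$ be rich, and let $X\subseteq\mathcal L$ be an $n^{-\gamma}$-sparse set. There is an $o(1)$-sparse matching $\mathcal N\subseteq\mathcal A$, meeting no line of $X$, with the following property. For every balanced $L\subseteq X$, some $M\subseteq\mathcal A$ satisfies $\partial M=L+\partial\mathcal N$.

*Proof.* Lemmas 9 and 8 give an $O(n^{-\gamma'})$-sparse multiset $\mathcal F$ in $\mathcal A$ that spans $X$ and has $O(1)$ points on each line. Take a positive and a negative copy of each member. Call a line *old* if it is in $X$ or meets $\mathcal F$.

We apply Lemma 7 four times. Each time we use good boxes whose fresh lines avoid the old lines and all lines of earlier boxes. All roots and corners will lie in $\mathcal A$. Each point is used in $O(1)$ roots, so the sparsity remains $O(n^{-\gamma'})$.

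*Round 1.* Exchange every signed copy.

*Round 2.* Exchange once more every resulting negative point that lies on an old line.

Let $\mathcal G$ be the signed family after these two rounds. Each of its points lies on at most one old line. Each line that was fresh in these rounds contains exactly two points of $\mathcal G$. They have opposite signs and descend from the same signed copy.

For a negative $q\in\mathcal G$ on an old line, call the positive points on its other $r-1$ lines its *companions*. They belong to the same second-round box as $q$, and $q$ is the only outer corner of that box on an old line. Hence companions lie on no old line, and different points $q$ have disjoint sets of companions.

*Round 3.* For every positive $p\in\mathcal G$ and negative $q\in\mathcal G$ on a common old line, choose a box for exchanging $\delta_p-\delta_q$. Call its outer corners adjacent to $q$ *exceptional*. They are negative. Every other negative outer corner lies only on fresh lines of this box.

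*Round 4.* For each exceptional corner $q'$ adjacent to $q$, let $p'$ be the companion of $q$ on the line $qq'$. Choose a box for exchanging $\delta_{p'}-\delta_{q'}$.

Let $\mathcal N$ consist of the negative points of $\mathcal G$ on no old line, the nonexceptional negative outer corners of round 3, and the negative outer corners of round 4. No point of $\mathcal N$ lies on an old line. Every other line contains at most one, as follows.

* A line fresh in round 1 or 2 contains one negative point of $\mathcal G$. Any later outer corner on it is positive or exceptional.
* A line fresh in round 3 contains one negative corner of its box. If that corner is exceptional, the line contains exactly one outer corner from round 4. Otherwise it contains none.
* A line fresh in round 4 contains one negative corner.

So $\mathcal N$ is a matching.

Given a balanced $L\subseteq X$, represent it by a selection of the signed copies, and perform their exchanges from rounds 1 and 2. Since $L\ge0$, each old line has at least as many selected positive points as selected negative points. Pair each negative point with its own positive point on that line, and perform the corresponding exchanges of round 3.

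Now remove all resulting exceptional corners by the exchanges of round 4. The companions needed are present, because they descend from the same copies as their points $q$. Each is needed only once.

We obtain $L=\partial P-\partial\mathcal N'$, where $P$ is a multiset in $\mathcal A$ and $\mathcal N'\subseteq\mathcal N$. Take $M=P+(\mathcal N\setminus\mathcal N')$. Its line sums are $L+\partial\mathcal N\le1$, so it is a set. ∎

## 5. Proof of Theorem 3

For $D\subseteq\mathcal L$, let $\mathcal A_D$ be the set of points of $\mathcal A$ lying on no line of $D$.

**Lemma 11.** Let $(\mathcal L,\mathcal A)$ be rich and let $D\subseteq\mathcal L$ be $o(1)$-sparse. Every balanced $J$ supported on $\mathcal L\setminus D$ equals $\partial f$ for some $f$ supported on $\mathcal A_D$ with $\|f\|_\infty=O(\|J\|_\infty/n)$.

*Proof.* Normalise so that $\|J\|_\infty=1$, and start with the real solution of Lemma 5. We use only good boxes whose fresh lines avoid $D$. By $(\ast)$, these are at least half of the good boxes on each root.

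Exchange the weight at each point, averaging over such boxes. Each box receives a coefficient $O(n^{-r-1})$, and each point lies in $O(n^r)$ boxes. So the total absolute weight arriving at any point is $O(1/n)$.

All outer corners lie in $\mathcal A_D$, except those adjacent to their root along a line $\ell\notin\mathcal L\setminus D$. For each such $\ell$, let $U_\ell$ be the set of corners arising in this way, and let $g_\ell$ be the weight they receive in this way. Then $|U_\ell|\ge\eta n/2$ and $\sum_x g_\ell(x)=J(\ell)=0$. Therefore
$$g_\ell=\sum_{x,x'\in U_\ell}\frac{g_\ell(x)}{|U_\ell|}(\delta_x-\delta_{x'}).$$

Condition (R2) applies to each pair of distinct points here, and their lines other than $\ell$ avoid $D$. Exchange each difference, again averaging. Now all outer corners lie in $\mathcal A_D$. Each box receives a coefficient $O(n^{-2}n^{1-r})$, so the weights remain $O(1/n)$. ∎

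**Lemma 12.** Let $L$ be a $\theta$-sparse set of lines. Suppose each $\ell\in L$ has at least $\xi n$ permitted points, all lying on no other line of $L$. If $\theta=o(\xi^2)$, then some $O(\theta/\xi)$-sparse matching consists of one permitted point on each $\ell\in L$.

*Proof.* For each line in turn, choose uniformly a permitted point that is collinear with no earlier choice. Stop if the choices cease to be $C\theta/\xi$-sparse. Only earlier points in the $r-1$ planes through the current line exclude anything, so at least $\xi n/2$ choices remain.

A plane receives at most $\theta n$ points from lines inside it. It is crossed by $O(\theta n^2)$ other lines of $L$, each contributing with conditional probability at most $2/(\xi n)$. By concentration, the process succeeds with high probability when $C$ is large. ∎

*Proof of Theorem 3.* Put $\alpha=1/(100r^2)$ and $p=n^{-\alpha/(2r)}$. The upper bound on $w$ shows that each line of $\mathcal L$ has at least $\eta n$ points in $\mathcal A$.

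**Reserve.** Put each line of $\mathcal L$ into $X_0$ independently with probability $p$. By Chernoff's bounds we may assume two things. First, $X_0$ is $3p$-sparse. Second, each $\ell\in\mathcal L$ has at least $\eta p^{r-1}n/2$ points of $\mathcal A$ whose other lines all lie in $X_0$.

On each line of $X_0$, only $O(pn)$ points lie on another line of $X_0$. So Lemma 12, with $\xi=\eta/2$, gives an $O(p)$-sparse matching $M_0\subseteq\mathcal A$ covering $X_0$. Then $X=\partial M_0$ is a balanced $O(p)$-sparse set containing $X_0$.

Take $\mathcal N$ from Lemma 10 for this $X$, and put $D=X+\partial\mathcal N$. This set is balanced and $o(1)$-sparse.

**Regularise.** Let $w_0$ be the restriction of $w$ to $\mathcal A_D$. Each line of $\mathcal L\setminus D$ loses only $o(n)$ points. So $J=\mathcal L-D-\partial w_0$ is balanced, is supported on $\mathcal L\setminus D$, and has entries $o(1)$. Adding the correction from Lemma 11 gives a nonnegative $w'$ on $\mathcal A_D$ with $w'=O(1/n)$ and $\partial w'=\mathcal L-D$.

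**Nibble.** For a small constant $c>0$, retain each $x\in\mathcal A_D$ independently with probability $cnw'(x)$. We may assume each line of $\mathcal L\setminus D$ has $cn\pm n^{0.6}$ retained points.

View these lines as vertices and the retained points as edges of an $r$-uniform hypergraph. Its codegrees are at most 1. Apply the nibble with $\Delta=cn+n^{0.6}$. For each plane containing at least $n^{2/3}$ lines of $\mathcal L\setminus D$, use its retained points as one of the sets $E$. We get a matching $M_1\subseteq\mathcal A_D$ for which $L_1=\mathcal L-D-\partial M_1$ is $O(n^{-\alpha})$-sparse.

**Cover and absorb.** Since $n^{-\alpha}=o(p^{2r-2})$, Lemma 12 gives a matching $M_2\subseteq\mathcal A$ that covers $L_1$ and otherwise uses only lines of $X_0$. Now
$$L=\mathcal L-\partial(\mathcal N+M_1+M_2)$$
is a balanced subset of $X$. Lemma 10 gives $M_3\subseteq\mathcal A$ with $\partial M_3=L+\partial\mathcal N$. Then $\partial(M_1+M_2+M_3)=\mathcal L$. ∎

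## 6. Thin nonextendible hypercuboids

Fix $d\ge3$, and put $G=\mathbb F_2^{d-1}$ and $q=2^{d-1}$. For labellings $\lambda_1,\dots,\lambda_d:[n]\to G$, let
$$F=\Big\{x\in[n]^d:\sum_i\lambda_i(x_i)=0\Big\}.$$
Call the fibres of the $\lambda_i$ *classes*. Each line meets $F$ in a copy of one class.

**Lemma 13.** The labellings can be chosen so that all classes have size between $\lfloor n/q\rfloor-1$ and $\lceil n/q\rceil+1$, and every layer meets $F$ in an odd number of points.

*Proof.* Modulo 2, the indicator of $F$ is
$$\prod_{j=1}^{d-1}\Big(1+\sum_{i=1}^d\lambda_i(x_i)_j\Big).$$
Each term in its expansion depends on at most $d-1$ coordinates of $x$. A layer projects bijectively onto any $d-1$ coordinates. So the parity of $|T\cap F|$ is the same for all layers $T$.

Start with classes as equal in size as possible. For $a\in G$, add $a_ie_i$ to $\lambda_i(1)$ for each $i\le d-1$, and call the resulting set $F_a$.

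If $x_i\ne1$ for some $i\le d-1$, then membership of $x$ in $F_a$ does not depend on $a_i$. So $x$ lies in an even number of the $F_a$. Otherwise $x$ lies in exactly one of them. A layer $T$ has exactly one point with $x_1=\dots=x_{d-1}=1$. Hence $\sum_a|T\cap F_a|$ is odd, and some $F_a$ works. ∎

For $d=3$ this proves the second assertion of Theorem 2.

To finish Theorem 1, we cover this set $F$ by disjoint layers. Fix $\varepsilon\in(0,1)$. We will construct a rich $k$-regular set $H\supseteq F$ with $k\le(1/q+\varepsilon)n$. Corollary 4 then splits $H$ into $k$ layers, and Lemma 13 shows that no layer can be added.

Call a product of $d$ classes, one from each coordinate, a *block*. A *segment* is a line of a block. The set $U=[n]^d\setminus F$ is a union of blocks.

**Step 1: local relations.** On $G^d$, let $E_i$ denote averaging in coordinate $i$, and put $Q=\prod_i(I-E_i)$. Every function $Qg$ has zero line sums. The set $F_0=\{y\in G^d:\sum_i y_i=0\}$ meets each line once. Since the $E_i$ are commuting orthogonal projections, every $g$ supported on $F_0$ satisfies
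$$\langle Qg,g\rangle\ge\|g\|_2^2-\sum_i\|E_ig\|_2^2=(1-d/q)\|g\|_2^2 .$$
As $d<q$, the rational linear map $g\mapsto(Qg)|_{F_0}$ is invertible.

Clearing denominators gives a positive integer $K=K(d)$ with the following property. Let $t\in F$, and let $\Gamma\ni t$ be a subgrid using exactly one element of each class in each coordinate. Then there is an integral $h_{t,\Gamma}$, supported on $\Gamma$ and with entries $O(1)$, such that
$$\partial h_{t,\Gamma}=0,\qquad h_{t,\Gamma}|_F=K\delta_t .$$

**Step 2: a regular integer weighting of $U$.** Choose a multiple $m$ of $K$ with $m=(1-\varepsilon)(1-1/q)n+O(1)$. The function $m-(1-\varepsilon)\partial U$ is balanced and bounded. By Lemma 5, it equals $\partial f$ with $f=O(1/n)$.

Subtract $K^{-1}\sum_{t\in F}f(t)\,\mathbb E_\Gamma h_{t,\Gamma}$ from $f$, where $\Gamma\ni t$ is uniformly random. A point differing from $t$ in $j$ coordinates lies in $\Gamma$ with probability $O(n^{-j})$. So the result is still $O(1/n)$, and it vanishes on $F$. Adding $(1-\varepsilon)U$ gives a function $v$ supported on $U$, with $\partial v=m$ and $v=1-\varepsilon+O(1/n)$ on $U$.

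Next fix one subgrid $\Gamma(t)$ for each $t\in F$, and define
$$Rg=Kg-\sum_{t\in F}g(t)h_{t,\Gamma(t)}.$$
This map preserves integrality, and its image is supported on $U$. It satisfies $\partial Rg=K\partial g$ and $\|Rg\|_1=O(\|g\|_1)$.

Take any layer $T$ and put $u_0=(m/K)RT$. The function $v-u_0$ lies in $\ker\partial$ and vanishes on $F$. It therefore equals $R(v-u_0)/K$, which by Lemma 5 is a real combination of the $R\chi_B$.

Round the coefficients, applying the rounding theorem to the vectors of segment sums of the $R\chi_B$. We obtain an integral $u$, supported on $U$, with $\partial u=m$. Its sum on each segment in $U$ is $(1-\varepsilon)n/q+O(1)$.

**Step 3: a regular subset of $U$.** Let $Z$ contain each point of $U$ independently with probability $1-\varepsilon$. With high probability:

(a) the sum of $u-Z$ on each segment is $O(n^{0.6})$;

(b) for each $x\in U$ and each prescription of which outer corners belong to $Z$, a fixed positive proportion of the boxes on $x$ lie in its block and follow that prescription;

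(c) on each root, a fixed positive proportion of the boxes have no outer corner in $Z$.

Property (a) is Chernoff's bound. For (b) and (c), choose the free coordinates one at a time. Chernoff's bound applies simultaneously to the polynomially many families of at most $2^{d-1}$ parallel lines that can arise.

Apply Lemma 6 in each block of $U$, with $\delta=0.1$. This gives an integral $g$ on $U$ with $\partial(Z+g)=m$ and $\partial|g|=O(n^{0.7})$. Regard $g$ as a multiset of signed points. For each of them, permit the boxes in its block whose exchange has all negative outer corners in $Z$ and all positive outer corners outside $Z$.

Give each signed point an independent uniform extra coordinate in $[n]$. With high probability the resulting multiset in $[n]^{d+1}$ is $O(n^{-0.3})$-sparse. By (b), we may apply Lemma 7 there, permitting the boxes whose projections are permitted.

Each outer corner $y$ of a projected box gives a fresh line $\{y\}\times[n]$. So the outer corners of the projected boxes are all distinct. Sparsity in the planes $\ell\times[n]$ shows that each line $\ell$ of $[n]^d$ contains $O(n^{0.7})$ of them.

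These exchanges turn $Z+g$ into an $m$-regular *set* $Z'\subseteq U$, which differs from $Z$ in $O(n^{0.7})$ points per line. Such changes affect only an $o(1)$ proportion of the boxes on any root. By (c), the set $H=[n]^d\setminus Z'$ is rich. It contains $F$ and is regular of degree $n-m\le(1/q+\varepsilon)n$.

Thus $\mathrm{NE}_d(n)\le(2^{1-d}+\varepsilon)n$ for large $n$, which completes the proof of Theorem 1. ∎

## 7. Avoiding arbitrary arrays

By (1) and Theorem 3, the first assertion of Theorem 2 follows from the next result.

**Proposition 14.** Let $F\subseteq[n]^3$ have at most $n/4$ points on each line. Then some $w:[n]^3\setminus F\to[1/(100n),19/n]$ has all line sums equal to 1.

*Proof.* In this proof, norms and inner products are those of $L^2$ for uniform probability measures. We write $\{i,j,k\}=\{1,2,3\}$.

For $\psi\ge0$ on $[n]^3$, let $\mu$ be its mean. Let $m_i$ and $a_{ij}$ be its conditional means given $x_i$ and given $(x_i,x_j)$. Put
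$$u_i=m_i-\mu,\qquad b_{ij}=a_{ij}-\mu-u_i-u_j.$$
Then $\psi=\mu+\sum u_i+\sum b_{ij}+\psi^\circ$ is an orthogonal decomposition, and $\psi^\circ$ has zero line means. Define
$$W=W(\psi)=1+\sum_i u_i+\sum_{i<j} b_{ij}(1-u_k).$$
The mean of $W$ in direction $k$ is $1-\mu+a_{ij}$. Hence **$W-\psi$ has mean $1-\mu$ on every line**. We seek $\psi$ with $\psi=1_FW$.

**Positivity.** Let $M=0.45$. Let $\mathcal C$ be the compact convex set of all $\psi\ge0$ with $\mu\le1/4$ and $m_1,m_2,m_3\le M$ pointwise. Expanding gives
$$W=P+\sum_{i<j}a_{ij}(1-u_k),\qquad P=1+3\mu^2-(1+3\mu)\sum_i m_i+2\sum_{i<j}m_im_j.\tag{3}$$
For fixed $\mu$, the polynomial $P$ is affine in each $m_i$. At the vertices of $[0,M]^3$ its values are
$$1+3\mu^2,\quad 0.55-1.35\mu+3\mu^2,\quad 0.505-2.7\mu+3\mu^2,\quad 0.865-4.05\mu+3\mu^2 .$$
For $0\le\mu\le1/4$, all four lie in $[0.01,2]$. Also $0<1-u_k\le5/4$. Thus $W\ge0.01$ for $\psi\in\mathcal C$.

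Map $\psi\in\mathcal C$ to $t1_FW$, where $t\in(0,1]$ is as large as possible subject to $t1_FW\in\mathcal C$. This map is continuous, so Brouwer's theorem gives a fixed point $\psi=t1_FW$.

Suppose for a contradiction that $t<1$. Then $\mu=1/4$ or some $m_i$ attains the value $M$. Also $\|\psi\|^2<\langle\psi,W\rangle$.

**A global estimate.** Put
$$\sigma_i=\|u_i\|,\qquad s=\sigma_1+\sigma_2+\sigma_3,\qquad \tau=\max\|b_{ij}\|,\qquad z=\|\psi^\circ\|.$$
The function $\sum b_{ij}u_k$ has zero line means and norm at most $\tau s$. So $\|\psi\|^2<\langle\psi,W\rangle$ gives
$$z^2<\mu-\mu^2+z\tau s.\tag{4}$$

Since $\psi$ is supported on $F$, Cauchy–Schwarz along lines gives $4\|a_{ij}\|^2\le\|\psi\|^2$. Say $\tau=\|b_{23}\|$. Expanding $\|\psi\|^2\ge2\|a_{23}\|^2+\|a_{12}\|^2+\|a_{13}\|^2$ yields
$$z^2\ge3\mu^2+\tau^2+\sigma_1^2+2\sigma_2^2+2\sigma_3^2\ge3\mu^2+\tau^2+s^2/2 .$$
Together with (4), this gives
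$$\tau^2+s^2/2-z\tau s<\mu-4\mu^2\le1/16.\tag{5}$$

As $0\le m_i\le M$, we have $s\le3M/2=0.675$. Since $\tau\le z$, inequality (4) gives $0.325z^2<3/16$, so $z<0.8$. Now (5) and $\tau^2+s^2/2\ge\sqrt2\,\tau s$ give $\tau s<1/8$. Using (4) again, $z^2<3/16+z/8$, so $z<1/2$. Therefore
$$0\le\tau^2+s^2/2-\tau s/2<\mu-4\mu^2.\tag{6}$$
In particular $\mu<1/4$. Inequality (6) is symmetric in the coordinates, so after relabelling we may assume that $m_1(x)=M$ for some $x$.

**An estimate in one slice.** Work in the slice $x_1=x$. For $j=2,3$, put $\beta_j=a_{1j}(x,\cdot)-M$, and let $\beta^2=\|\beta_2\|^2+\|\beta_3\|^2$. On this slice,
$$\psi=M+\beta_2+\beta_3+\phi,\qquad W=1-\mu+M+\beta_2+\beta_3+Y,$$
where $\phi$ has zero row and column means, as does
$$Y=(1-M+\mu)b_{23}-\beta_2u_3-\beta_3u_2+2u_2u_3 .$$

Since $\psi^2\le\psi W$ pointwise, we get
$$\|\phi\|^2\le(1-\mu)M+\|\phi\|\,\|Y\|.$$
Cauchy–Schwarz along the rows and the columns gives $M^2+\beta^2+\|\phi\|^2\ge4M^2+2\beta^2$, that is, $\|\phi\|^2\ge3M^2+\beta^2$. Write $e^2=\sigma_2^2+\sigma_3^2$. Dividing the last display by $\|\phi\|\ge\sqrt3M$, we obtain
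$$\sqrt{3M^2+\beta^2}\le\|\phi\|\le\frac{1-\mu}{\sqrt3}+(0.55+\mu)\tau+\beta e+2\sigma_2\sigma_3 .$$

By Cauchy–Schwarz and $\sqrt3M<1$, the left side is at least
$$\sqrt3M\sqrt{1-e^2}+\beta e\ge\sqrt3M-e^2+\beta e.$$
Since $\sqrt3M-1/\sqrt3>0.2$ and $e^2+2\sigma_2\sigma_3\le s^2$, it follows that
$$0.2<(0.55+\mu)\tau+s^2-\mu/2 .$$
Add $3(\mu-4\mu^2-\tau^2-s^2/2+\tau s/2)$ to the right side. This quantity is positive by (6), so
$$\begin{aligned}
0.2&<(0.55+\mu)\tau-\tfrac{15}{8}\tau^2-\tfrac12\big(s-\tfrac32\tau\big)^2+2.5\mu-12\mu^2\\
&\le\tfrac2{15}(0.55+\mu)^2+2.5\mu-12\mu^2\\
&\le0.041+2.65\mu-11.8\mu^2<0.19 .
\end{aligned}$$
This contradiction shows that $t=1$.

**Conclusion.** The function $w=(W-\psi)/((1-\mu)n)$ vanishes on $F$ and has all line sums 1. Off $F$ it equals $W/((1-\mu)n)$, which is at least $1/(100n)$.

Finally, averaging $\psi=1_FW$ in direction $k$ and using (3) gives
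$$a_{ij}\le\tfrac14\big(2+\tfrac54a_{ij}\big)+\tfrac54(m_i+m_j).$$
Hence $a_{ij}<3$, so $W<14$ and $w<19/n$. ∎
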